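\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[a4paper,margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\sd}{\mathbin{\triangle}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}

\title[Local minimality of the ball]{On the local minimality of the ball for higher Dirichlet eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the minimization of the Dirichlet eigenvalue $\la_k(\Om)$ among open sets of $\R^d$ of given measure. The ball is conjectured to be optimal for $k=d+1$, and in the plane it is known to be stable under smooth perturbations. We settle the local form of the problem in every dimension $d\ge2$, for arbitrary open competitors: the ball is a local minimizer of $\la_k$ in the $L^1$ distance if and only if $k=1$ or $k=d+1$. In these two cases a sharp quantitative estimate holds. We also determine which finite unions of separated balls are local minimizers. The global conjecture remains open.
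\end{abstract}

\maketitle

\section{Introduction}\label{sintro}

Let $d\ge2$. By a {\it domain} we mean any nonempty open subset of $\R^d$ of finite Lebesgue measure; it need not be bounded, connected or regular. The eigenvalues of the Dirichlet Laplacian on a domain $\Om$, repeated according to multiplicity, are given by
$$\la_k(\Om)=\min_{\substack{E\subset H^1_0(\Om)\\ \dim E=k}}\ \max_{u\in E\setminus\{0\}}\frac{\int|\nabla u|^2\,dx}{\int u^2\,dx}.$$
Functions of $H^1_0(\Om)$ are always extended by zero, and an integral with no set specified is taken over $\R^d$. Since $\la_k(t\Om)=t^{-2}\la_k(\Om)$, minimizing $\la_k$ at fixed measure amounts to minimizing
$$F_k(\Om)=|\Om|^{2/d}\la_k(\Om).$$
We call a domain $\Theta$ a {\it local minimizer} of $F_k$ if, for some $\delta>0$,
$$F_k(\Om)\ge F_k(\Theta)\qquad\text{for every domain $\Om$ with }|\Om\sd\Theta|<\delta.$$
The competitors may thus have holes, cracks, long tentacles or distant components.

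There is a large literature on the minimization of $F_k$, surveyed in \cite{H06}, \cite{H17}. The facts closest to our subject are the following.
\begin{itemize}
\item[-]The ball minimizes $F_1$ (Faber--Krahn) and two disjoint equal balls minimize $F_2$ (Krahn--Szeg\H{o}). For every $k$ a quasi-open minimizer exists, see \cite{B12}, \cite{MP13}.
\item[-]In the plane, Wolf and Keller \cite{WK94} showed by a perturbation expansion that the disk is a weak local minimizer of $F_3$, that is, along smooth deformations of the boundary. Berger \cite{Be15} proved that this fails for every $k\ne1,3$. For related recent work see \cite{Ba26}, \cite{DZ26}.
\item[-]The deficit $F_1(\Om)-F_1(B)$ controls the square of the $L^1$ distance of $\Om$ from the balls \cite{BDV15}, and also the variation of all the other eigenvalues \cite{BLNP}.
\end{itemize}
On the basis of \cite{WK94} and of the computations in \cite{O04}, \cite{AF12} and \cite[Chapter 11]{H17}, it is conjectured that:
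\begin{itemize}
\item[-]the ball minimizes $F_{d+1}$, and in particular the disk minimizes $F_3$;
\item[-]in the plane, $F_4$ is minimized by the disjoint union of two disks $D_1,D_2$ such that $\la_1(D_1)=\la_3(D_2)$.
\end{itemize}
These global statements are not proved here. We prove their local versions, and we decide the local question for every other index as well. In every dimension $d\ge2$:
\begin{itemize}
\item[-]the ball is a local minimizer of $F_{d+1}$, and near the ball the deficit controls the square of the $L^1$ distance from the balls (Theorem \ref{tlocal});
\item[-]for $k\ne1,d+1$ the ball is not a local minimizer of $F_k$, and so it is not a global one (Theorem \ref{tnot});
\item[-]a finite union $\Theta$ of balls with disjoint closures is a local minimizer of $F_k$ exactly when $\la_k(\Theta)$ is the first or the $(d+1)$-th eigenvalue of each ball and these indices add up to $k$ (Theorem \ref{tunion}). This covers the pair of disks above.
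\end{itemize}

The usual passage from smooth perturbations (for which see \cite{DL19}) to $L^1$ perturbations is the selection principle of \cite{CL12}, \cite{AFM13}, \cite{BDV15}, which relies on the regularity of minimizers of a penalized problem. For $\la_{d+1}$ that problem is vectorial and degenerate, since the eigenvalue is multiple and all its eigenfunctions vanish at the center of the ball; we refer to \cite{KL19} for the regularity theory in the degenerate case. Nor can the deficit of $F_{d+1}$ be bounded from below by a multiple of that of $F_1$ (Remark \ref{rsharp}).

Our argument uses no regularity theory. We continue the eigenfunctions of the ball harmonically to its exterior and complete a square, as in Thomson's principle. The result is an exact identity, valid on every domain, from which the second variation can be extracted by weak compactness. The treatment of the multiple eigenvalue follows the classical pattern of \cite{WK94}: harmonics of degree two split it at first order, while the higher ones act at second order. The proof applies also to $k=1$, where it gives back, near the ball, the known inequality of \cite{BDV15}. We include that case because it is needed in Section \ref{sunion}.

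\section{The spectrum of the ball}\label{sball}

We denote by $B$ the unit ball centered at the origin and set $S=\partial B$, $x=r\omega$ with $\omega\in S$, and $\nu=d/2-1$. The norms of $L^2(\R^d)$ and $L^2(S)$ are $\|\cdot\|$ and $\|\cdot\|_S$. We write $\HH_m$ for the spherical harmonics of degree $m$ and $P_m$ for the orthogonal projection of $L^2(S)$ onto $\HH_m$, acting componentwise on vector functions. The letters $c,C$ stand for positive constants that may change from line to line.

Let $j_{\mu,s}$ be the $s$-th positive zero of the Bessel function $J_\mu$. The eigenvalues of $B$ are the numbers $j_{\nu+\ell,s}^2$ with $\ell\ge0$ and $s\ge1$. The corresponding eigenfunctions are the products of $r^{-\nu}J_{\nu+\ell}(j_{\nu+\ell,s}r)$ with the elements of $\HH_\ell$. We need three classical facts, see \cite[\S15.22, \S15.28, \S15.51]{W44}:
\begin{itemize}
\item the zeros interlace: $j_{\mu,s}<j_{\mu+1,s}<j_{\mu,s+1}$;
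\item by Siegel's theorem, $J_{\nu+\ell}$ and $J_{\nu+m}$ have no common positive zero if $\ell\ne m$;
\item Rayleigh's formula gives $\sum_sj_{\mu,s}^{-4}=\big(16(\mu+1)^2(\mu+2)\big)^{-1}$.
\end{itemize}
In particular
$$\la_1(B)=j_{\nu,1}^2<\la_2(B)=\dots=\la_{d+1}(B)=j_{\nu+1,1}^2<\la_{d+2}(B).$$

Fix $\ell\in\{0,1\}$ and $s\ge1$, and set $\kappa=j_{\nu+\ell,s}$, $b=\kappa^2$. We put $N=1$ and $Y=1$ if $\ell=0$, and $N=d$ and $Y(\omega)=\omega$ if $\ell=1$. The eigenspace of $b$ is spanned by the $N$ components of
$$U(x)=f(r)Y(\omega),$$
where $f$ is the multiple of $r^{-\nu}J_{\nu+\ell}(\kappa r)$ with $f'(1)=-1$. The function $U$ solves $\Delta U+bU=0$ on all of $\R^d$, and the equation gives
\begin{equation}\label{fone}
f(1)=0,\qquad f'(1)=-1,\qquad f''(1)=d-1.
\end{equation}
We use the forms
$$q_A(u,v)=\int_A(\nabla u\cdot\nabla v-buv)\,dx,\qquad q_A(u)=q_A(u,u),$$
and drop the index when $A=\R^d$. For a vector function, $q_A(u)$ is the sum over the components.

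Let $a_m=J_{\nu+m}(\kappa)$, so that $a_m=0$ only for $m=\ell$. For $m\ne\ell$, the solution of $\Delta v+bv=0$ in $B$ of angular degree $m$ with boundary value $h\in\HH_m$ has normal derivative $D_mh$. By the recurrence relations for Bessel functions,
\begin{equation}\label{rec}
D_m=m-\kappa\frac{a_{m+1}}{a_m}=\kappa\frac{a_{m-1}}{a_m}-(m+d-2),\qquad a_{m-1}+a_{m+1}=\frac{2m+d-2}{\kappa}\,a_m.
\end{equation}
Notice that $D_m>0$ for large $m$. For $L\ge\ell+2$ we define
$$\gamma_L=\begin{cases}
D_L+d-1&\text{if }\ell=0,\\
p_L^+(D_{L+1}+d-1)+p_L^-(D_{L-1}+d-1)&\text{if }\ell=1,
\end{cases}$$
where
$$p_L^+=\frac{L+d-2}{2L+d-2},\qquad p_L^-=\frac{L}{2L+d-2}.$$

\begin{lemm}\label{lmodes}
Let $h\in L^2(S)$ satisfy $P_Lh=0$ for $L\le\ell+1$. Then $P_m(hY)=0$ for $m\le\ell$ and, as an identity in $(-\infty,+\infty]$,
$$\sum_{m\ge\ell+1}(D_m+d-1)\|P_m(hY)\|_S^2=\sum_{L\ge\ell+2}\gamma_L\|P_Lh\|_S^2.$$
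\end{lemm}

\begin{proof}
Only $\ell=1$ needs an argument. Extend $h_L=P_Lh$ to a homogeneous harmonic polynomial. In the decomposition
$$h_L\omega=\Big(h_L\omega-\frac{\nabla h_L}{2L+d-2}\Big)+\frac{\nabla h_L}{2L+d-2}\qquad\text{on }S,$$
the two terms have components in $\HH_{L+1}$ and in $\HH_{L-1}$ respectively. Since $\|\nabla h_L\|_S^2=L(2L+d-2)\|h_L\|_S^2$, their squared norms are $p_L^+\|h_L\|_S^2$ and $p_L^-\|h_L\|_S^2$. Moreover
$$P_m(h\omega)=P_m(h_{m-1}\omega)+P_m(h_{m+1}\omega).$$
The only degree shared by $h_{m-1}\omega$ and $h_{m+1}\omega$ is $m$, so the scalar product of these two terms is $\int_Sh_{m-1}h_{m+1}=0$. It remains to rearrange a series with finitely many negative terms.
\end{proof}

\begin{lemm}\label{lsign}
If $s=1$, then $\gamma_L>0$ for every $L\ge\ell+2$. If $s\ge2$, then $\gamma_L<0$ for some $L\ge\ell+2$.
\end{lemm}

\begin{proof}
Let $s=1$. For $m\ge\ell+1$ we have $\kappa<j_{\nu+m,1}$, and therefore
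\begin{equation}\label{varD}
D_m=\min\Big\{\int_0^1\Big(\varphi'^2+\frac{m(m+d-2)}{r^2}\varphi^2-b\varphi^2\Big)r^{d-1}\,dr\ :\ \varphi(1)=1\Big\}.
\end{equation}
Hence $D_m$ is strictly increasing for $m\ge\ell+1$. By \eqref{rec} we also have $D_{\ell+1}+d-1=-\ell$, which settles the case $\ell=0$. For $\ell=1$, Rayleigh's formula with $\mu=d/2$ gives $\kappa^2>2(d+2)\sqrt{d/2+2}>3(d+2)$, so that by \eqref{rec}
$$D_3+d-1=\frac{\kappa^2}{d+2}-2>1.$$
For $L\ge3$ it follows that $\gamma_L>p_L^+-p_L^-\ge0$.

Let $s\ge2$. Then $j_{\nu+\ell+1,1}<\kappa$. If $i$ is the largest integer with $j_{\nu+i,1}<\kappa$, then $\kappa<j_{\nu+i+1,1}<j_{\nu+i,2}$, so that $a_i<0<a_{i+1}$. We may thus consider the smallest $m\ge\ell+1$ such that $a_ma_{m+1}<0$. By \eqref{rec}, $a_{\ell+1}$ and $a_{\ell+2}$ have the same sign; hence $m\ge\ell+2$ and $a_{m-1}a_m>0$. If $\ell=0$, we get
$$\gamma_{m+1}=\kappa\frac{a_m}{a_{m+1}}-m<0.$$
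If $\ell=1$, we use both expressions in \eqref{rec} and the relation $mp_m^+=(m+d-2)p_m^-$ to get
\[
\gamma_m=\kappa\Big(p_m^+\frac{a_m}{a_{m+1}}-p_m^-\frac{a_m}{a_{m-1}}\Big)<0.\qedhere
\]
\end{proof}

When $s=1$ we set $k=1$ if $\ell=0$ and $k=d+1$ if $\ell=1$, so that $b=\la_k(B)<\la_{k+1}(B)$. We denote by $E$ the span of the first $k$ eigenfunctions of $B$. Then
\begin{equation}\label{gap}
q(\xi)>0\qquad\text{for every }\xi\in H^1_0(B)\setminus\{0\}\text{ orthogonal to $E$ in }L^2.
\end{equation}

\begin{prop}\label{pstable}
Let $s=1$ and let $h\in L^2(S)$ satisfy $P_Lh=0$ for $L\le\ell+1$. Let $v\in H^1(B;\R^N)$ have trace $hY$ and components orthogonal to $E$ in $L^2(B)$. If
$$q_B(v)+(d-1)\|h\|_S^2\le0,$$
then $v=0$.
\end{prop}

\begin{proof}
Let $v_m$ be the part of $v$ of angular degree $m$, so that $q_B(v)=\sum_mq_B(v_m)$. For $m\le\ell$ the components of $v_m$ have zero trace and are orthogonal to $E$, hence $q_B(v_m)\ge0$. For $m\ge\ell+1$, \eqref{varD} gives $q_B(v_m)\ge D_m\|P_m(hY)\|_S^2$. Since $|Y|=1$, Lemma \ref{lmodes} yields
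$$0\ge q_B(v)+(d-1)\|h\|_S^2\ge\sum_{L\ge\ell+2}\gamma_L\|P_Lh\|_S^2.$$
By Lemma \ref{lsign} we have $h=0$, and then $v=0$ by \eqref{gap}.
\end{proof}

\section{An identity for arbitrary domains}\label{sid}

In this section and in the next one we take $s=1$. We define $V:\R^d\to\R^N$ by setting $V=U$ in $B$ and, for $r\ge1$,
$$V(x)=-\int_1^rt^{1-d}\,dt\quad\text{if }\ell=0,\qquad\qquad V(x)=\frac{r^{1-d}-r}{d}\,\omega\quad\text{if }\ell=1.$$
Outside $B$ the function $V$ is harmonic. By \eqref{fone} it is of class $C^2$ on $\R^d$. Its gradient is bounded, and
\begin{equation}\label{eqV}
-\Delta V=bV1_B\quad\text{in }\R^d,\qquad\qquad\nabla V_i=-Y_i\,\omega\quad\text{on }S.
\end{equation}
We also set
$$W=1-|\nabla V|^2,\qquad\rho(x)=\min\big\{\big||x|-1\big|,1\big\}.$$

\begin{lemm}\label{lW}
The function $W$ is radial and bounded, and
\begin{equation}\label{Wexp}
W=2(d-1)(r-1)+O\big((r-1)^2\big)\qquad\text{as }r\to1.
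\end{equation}
Moreover, there are a compact set $K\subset B$ and a constant $c>0$ such that
$$W\ge c\rho\ \text{ on }\R^d\setminus B,\qquad W\le-c\rho\ \text{ on }B\setminus K,\qquad|V|\ge c\ \text{ on }K.$$
\end{lemm}

\begin{proof}
For $r\ge1$ a direct computation gives
$$W=1-r^{2-2d}\quad\text{if }\ell=0,\qquad\qquad W=\frac{d-1}{d}\big(1-r^{-2d}\big)\quad\text{if }\ell=1.$$
For $r\le1$ we have $W=1-f'^2-\ell(d-1)f^2/r^2$. Together with \eqref{fone}, these formulas prove \eqref{Wexp} and the bound outside $B$.

If $\ell=0$, then $f>0$ on $[0,1)$ and we take $K=\{r\le1-\eta_0\}$ with $\eta_0$ small. If $\ell=1$, then $f>0$ on $(0,1)$ and we take $K=\{\eta_0\le r\le1-\eta_0\}$; in this case we still have to check that $W(0)<0$. By Poisson's integral, $f(r)$ is a constant multiple of $\int_S\theta_1\sin(\kappa r\theta_1)\,d\theta$. Differentiating, we find $|f'(0)|\ge|f'(1)|=1$, and therefore $W(0)=1-d\,f'(0)^2\le1-d<0$.
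\end{proof}

\begin{prop}\label{pid}
Let $\Om$ be a domain and $u\in H^1_0(\Om;\R^N)$. Set
$$\sigma=1_\Om-1_B,\qquad w=u-V1_B,\qquad G=1_\Om(\nabla u-\nabla V).$$
Then $w\in H^1(\R^d;\R^N)$ and, for $1\le i,j\le N$,
\begin{gather}
\nabla w=G+\sigma\nabla V,\label{gradw}\\
q(u_i,u_j)=\int G_i\cdot G_j\,dx-b\int w_iw_j\,dx-\int\sigma\,\nabla V_i\cdot\nabla V_j\,dx.\label{idmatrix}
\end{gather}
If in addition $|\Om|=|B|$, then
\begin{equation}\label{idtrace}
q(u)=\|G\|^2-b\|w\|^2+\int\sigma W\,dx.
\end{equation}
\end{prop}

\begin{proof}
Formula \eqref{gradw} holds because $V=0$ on $S$ and $\nabla u=0$ a.e. outside $\Om$. By \eqref{eqV},
$$\int\nabla\varphi\cdot\nabla V_j\,dx=b\int_B\varphi V_j\,dx$$
for $\varphi\in C_c^\infty(\Om)$. Since $\nabla V\in L^2(\Om)$, this extends to $\varphi\in H^1_0(\Om)$. Now
\begin{align*}
\int\nabla u_i\cdot\nabla u_j&=\int G_i\cdot G_j+\int(\nabla u_i\cdot\nabla V_j+\nabla u_j\cdot\nabla V_i)-\int_\Om\nabla V_i\cdot\nabla V_j,\\
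\int u_iu_j&=\int w_iw_j+\int_B(u_iV_j+u_jV_i)-\int_BV_iV_j.
\end{align*}
When we subtract $b$ times the second line from the first, the middle terms cancel. As $b\int_BV_iV_j=\int_B\nabla V_i\cdot\nabla V_j$, we obtain \eqref{idmatrix}. Taking the trace and adding $\int\sigma\,dx=0$ gives \eqref{idtrace}.
\end{proof}

\section{Local minimality for $k=1$ and $k=d+1$}\label{sloc}

Three elementary lemmas provide the center of the comparison ball and the functions to be inserted in Proposition \ref{pid}.

\begin{lemm}\label{lcenter}
If $|\Om\sd B|\le|B|/2$, there exists $y\in\R^d$ such that
$$|y|\le\frac{2|\Om\sd B|}{|B|},\qquad\int_{\Om\cap(2B+y)}(x-y)\,dx=0.$$
\end{lemm}

\begin{proof}
For $|y|\le1$ let
$$T(y)=\frac1{|B|}\int_{2B+y}(1_\Om-1_B)(x)\,(x-y)\,dx=y+\frac1{|B|}\int_{\Om\cap(2B+y)}(x-y)\,dx.$$
The map $T$ is continuous and $|T|\le2|\Om\sd B|/|B|\le1$. Brouwer's theorem gives a fixed point.
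\end{proof}

\begin{lemm}\label{lcomp}
Let $|\Om_n\sd B|\to0$. Every sequence $\xi_n\in H^1_0(\Om_n)$ bounded in $H^1(\R^d)$ has a subsequence converging, weakly in $H^1(\R^d)$ and strongly in $L^2(\R^d)$, to an element of $H^1_0(B)$. Moreover, $\liminf_n\la_i(\Om_n)\ge\la_i(B)$ for every $i$.
\end{lemm}

\begin{proof}
The sequence is bounded in $L^p(\R^d)$ for some $p>2$ and $|\Om_n\setminus B|\to0$, so $\xi_n\to0$ in $L^2(\R^d\setminus B)$. On $B$ we apply Rellich's theorem. The limit vanishes a.e. outside $B$, hence it belongs to $H^1_0(B)$. Applying this to the first $i$ eigenfunctions of $\Om_n$ and using the min-max formula proves the last assertion.
\end{proof}

\begin{lemm}\label{lselect}
Let $|\Om_n\sd B|\to0$ and $\limsup_n\la_k(\Om_n)\le b$, and let $E_n$ be the span of the first $k$ eigenfunctions of $\Om_n$. For large $n$ there exists $u_n\in(E_n)^N$ such that the components of $w_n=u_n-V1_B$ are orthogonal to $E$ in $L^2$, and $w_n\to0$ strongly in $H^1(\R^d)$.
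\end{lemm}

\begin{proof}
Let $\Pi$ be the orthogonal projection of $L^2(\R^d)$ onto $E$. We claim that $\|\Pi\xi\|\ge c\|\xi\|$ on $E_n$ for large $n$. Otherwise Lemma \ref{lcomp} would produce $\xi\in H^1_0(B)$ with $\|\xi\|=1$, $\Pi\xi=0$ and $q(\xi)\le0$, against \eqref{gap}. As $\dim E_n=\dim E$, there is a unique $u_{n,i}\in E_n$ with $\Pi u_{n,i}=V_i1_B$, and these functions are bounded in $H^1$.

Any limit point given by Lemma \ref{lcomp} has the form $V_i1_B+\xi$, with $\xi\in H^1_0(B)$ and $\Pi\xi=0$. It satisfies $0\ge q(V_i1_B+\xi)=q(\xi)$, so $\xi=0$. Thus $w_n\to0$ in $L^2$ and weakly in $H^1$. The convergence is strong because
\[
\limsup_n\|\nabla u_{n,i}\|^2\le b\int_BV_i^2\,dx=\int_B|\nabla V_i|^2\,dx.\qedhere
\]
\end{proof}

\begin{theo}[Local minimality of the ball]\label{tlocal}
Let $d\ge2$ and $k\in\{1,d+1\}$. There are $\delta,c_1,c_2>0$, depending only on $d$, with the following property. For every domain $\Om$ with $|\Om|=|B|$ and $|\Om\sd B|\le\delta$ there exists $y\in\R^d$, with $|y|\le2|\Om\sd B|/|B|$, such that
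\begin{equation}\label{main}
\la_k(\Om)-\la_k(B)\ge c_1\int_{\Om\sd(B+y)}\rho(x-y)\,dx\ge c_2\,|\Om\sd(B+y)|^2.
\end{equation}
In particular, the ball is a local minimizer of $F_{d+1}$.
\end{theo}

\begin{proof}
If $0<|A|\le1$, then $|A|\le Ct+t^{-1}\int_A\rho$ for $0<t\le1$, and the choice $t^2=\int_A\rho$ gives $|A|^2\le C\int_A\rho$. So the second inequality in \eqref{main} holds for small $\delta$. The final assertion follows from \eqref{main} by scaling.

We prove the first inequality, with $y$ given by Lemma \ref{lcenter}, by contradiction. If it fails, after a translation we find domains $\Om_n$ with $|\Om_n|=|B|$, $|\Om_n\sd B|\to0$ and
\begin{equation}\label{absurd}
\int_{\Om_n\cap2B}x\,dx=0,\qquad\la_k(\Om_n)-b<\frac1n\int_{\Om_n\sd B}\rho\,dx.
\end{equation}
Let $u_n$ be given by Lemma \ref{lselect}, define $\sigma_n,w_n,G_n$ as in Proposition \ref{pid}, and set
$$\eps_n^2=\|G_n\|^2+\|w_n\|^2+\int|\sigma_n|\rho\,dx.$$
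By \eqref{gradw} and Lemma \ref{lselect}, $\eps_n\to0$. For $\alpha\in\R^N\setminus\{0\}$ the function $\alpha\cdot u_n$ is a nonzero element of $E_n$, so \eqref{absurd} gives
\begin{equation}\label{upper}
q(\alpha\cdot u_n)<\frac{\eps_n^2}{n}\,\|\alpha\cdot u_n\|^2.
\end{equation}
In view of \eqref{idtrace}, this also shows that $\eps_n>0$. Below we pass to subsequences without relabeling.

\smallskip
{\it Step 1: the normal displacement.} Let $I=(1/2,3/2)$ and, for $\omega\in S$,
$$h_n(\omega)=\frac1{\eps_n}\int_I\sigma_n(r\omega)\,dr,\qquad m_n(\omega)=\int_I|\sigma_n(r\omega)|\,dr.$$
The integral of $|r-1|$ over a set of length $m$ is at least $m^2/4$. Hence
\begin{equation}\label{mbound}
\|m_n\|_S^2\le C\int|\sigma_n|\rho\,dx\le C\eps_n^2,
\end{equation}
and we may assume that $h_n\rightharpoonup h$ weakly in $L^2(S)$. Let $\varphi$ be a bounded Borel function on $\R^d$ which is Lipschitz on $\{r\in I\}$. On this shell $|\varphi(r\omega)r^{d-1}-\varphi(\omega)|\le C\rho$, while outside it $\rho\ge1/2$. Therefore
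\begin{equation}\label{limsigma}
\frac1{\eps_n}\int\sigma_n\varphi\,dx=\int_Sh_n\varphi+O(\eps_n)\longrightarrow\int_Sh\varphi.
\end{equation}
The choice $\varphi=1$ gives $P_0h=0$. By \eqref{absurd}, the choices $\varphi=x_i1_{2B}$ give $P_1h=0$. If $\ell=1$, we combine \eqref{idmatrix}, \eqref{eqV} and \eqref{limsigma} to obtain
$$\frac{q(\alpha\cdot u_n)}{\eps_n}\longrightarrow-\int_Sh\,(\alpha\cdot\omega)^2.$$
By \eqref{upper} the matrix $\int_Sh\,\omega\otimes\omega$ is positive semidefinite. Its trace is $\int_Sh=0$, so it vanishes, which means that $P_2h=0$. In both cases
\begin{equation}\label{lowmodes}
P_Lh=0\qquad\text{for }L\le\ell+1.
\end{equation}

\smallskip
{\it Step 2: compactness of $v_n=w_n/\eps_n$ in $L^2(\R^d)$.} Fix $0<\eta<1/2$. By \eqref{gradw},
$$\int_{\{\rho\ge\eta\}}|\nabla v_n|^2\,dx\le\frac{C}{\eps_n^2}\Big(\|G_n\|^2+\frac1\eta\int|\sigma_n|\rho\,dx\Big)\le\frac C\eta.$$
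Since $\|v_n\|\le1$, the sequence $v_n$ is precompact in $L^2(\{r<1-\eta\})$. On $\{r>1+\eta\}$ it is bounded in $L^p$ for some $p>2$, and it vanishes outside $\Om_n\setminus B$, whose measure tends to zero. So it tends to zero in $L^2(\{r>1+\eta\})$.

It remains to exclude concentration near $S$. For a.e. $\omega$ the function $r\mapsto w_n(r\omega)$ is absolutely continuous on $I$, and by \eqref{gradw}
$$\sup_{r\in I}|w_n(r\omega)|\le\int_I\big(|w_n|+|G_n|\big)(r\omega)\,dr+Cm_n(\omega).$$
We square, integrate over $S$ and use \eqref{mbound}. This gives
$$\int_{\{\rho\le\eta\}}|v_n|^2\,dx\le C\eta,$$
with $C$ independent of $n$ and $\eta$. We may thus assume that $v_n\to v$ strongly in $L^2(\R^d)$. The limit vanishes outside $B$ and its components are orthogonal to $E$.

\smallskip
{\it Step 3: the trace of $v$.} We may assume that $G_n/\eps_n\rightharpoonup G$ weakly in $L^2(\R^d)$. We divide \eqref{gradw} by $\eps_n$ and use \eqref{limsigma} and \eqref{eqV}. In the sense of distributions on $\R^d$ we find
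$$\nabla v_i=G_i-hY_i\,\omega\,\delta_S,$$
where $\delta_S$ is the surface measure on $S$ and $v_i$ is the $i$-th component of $v$. It follows that $v|_B\in H^1(B;\R^N)$ with gradient $G|_B$. Since $v=0$ outside $B$, comparison of the singular parts shows that the trace of $v|_B$ is $hY$. By weak lower semicontinuity and Step 2,
\begin{equation}\label{bulk}
\liminf_n\frac{\|G_n\|^2-b\|w_n\|^2}{\eps_n^2}\ge q_B(v).
\end{equation}

\smallskip
{\it Step 4: the term containing $W$.} Let $K$ be the set of Lemma \ref{lW}. On $K\setminus\Om_n$ we have $|w_n|=|V|\ge c$ a.e. Since $v_n$ converges in $L^2$ and $|K\setminus\Om_n|\to0$,
$$|K\setminus\Om_n|\le C\eps_n^2\int_{K\setminus\Om_n}|v_n|^2\,dx=o(\eps_n^2).$$
Outside $K$ we have $\sigma_nW=|\sigma_n||W|\ge c|\sigma_n|\rho$. Hence
\begin{equation}\label{coerc}
\int\sigma_nW\,dx=\int|\sigma_n||W|\,dx+o(\eps_n^2)\ge c\int|\sigma_n|\rho\,dx+o(\eps_n^2).
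\end{equation}
We also need a bound with the exact constant. Given a small $\eta>0$, set
$$m_n^+(\omega)=\int_1^{1+\eta}|\sigma_n(r\omega)|\,dr,\qquad m_n^-(\omega)=\int_{1-\eta}^1|\sigma_n(r\omega)|\,dr,\qquad\tilde h_n=\frac{m_n^+-m_n^-}{\eps_n}.$$
The sequence $\tilde h_n$ is bounded in $L^2(S)$ and $\|\tilde h_n-h_n\|_{L^1(S)}\le C\eps_n/\eta$, so $\tilde h_n\rightharpoonup h$ weakly in $L^2(S)$. On every ray,
$$\int_{1-\eta}^{1+\eta}|\sigma_n|\,|r-1|\,dr\ge\frac{(m_n^+)^2+(m_n^-)^2}{2}\ge\frac{\eps_n^2\tilde h_n^2}{2}.$$
By \eqref{Wexp} it follows that $\int|\sigma_n||W|\,dx\ge(d-1-C\eta)\eps_n^2\|\tilde h_n\|_S^2$. Letting $n\to\infty$ and then $\eta\to0$, we obtain
\begin{equation}\label{layer}
\liminf_n\frac1{\eps_n^2}\int\sigma_nW\,dx\ge(d-1)\|h\|_S^2.
\end{equation}

\smallskip
{\it Step 5: conclusion.} By \eqref{upper} we have $\limsup_nq(u_n)/\eps_n^2\le0$. Inserting \eqref{bulk} and \eqref{layer} in \eqref{idtrace} gives
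$$q_B(v)+(d-1)\|h\|_S^2\le0.$$
By \eqref{lowmodes} and Steps 2 and 3, Proposition \ref{pstable} applies, and $v=0$. Thus $\|w_n\|=o(\eps_n)$. But then \eqref{idtrace} and \eqref{coerc} yield
$$q(u_n)\ge\|G_n\|^2+c\int|\sigma_n|\rho\,dx+o(\eps_n^2)\ge\big(\min\{1,c\}+o(1)\big)\eps_n^2,$$
which contradicts \eqref{upper}.
\end{proof}

\section{Failure of local minimality for the other values of $k$}\label{snot}

We return to the notation of Section \ref{sball}, with $\ell\in\{0,1\}$ and any $s\ge1$. We denote by $k_0$ the number of eigenvalues of $B$ smaller than $b$, and we set $\beta=\int_BU_1^2\,dx$. The next lemma is the upper bound in the classical second order perturbation formula; we prove it for completeness.

\begin{lemm}\label{lpert}
Let $L\ge\ell+2$ and $h\in\HH_L$, and let $g\in C^\infty(S)$ satisfy $\int_Sg=-\frac{d-1}2\|h\|_S^2$. For small $t>0$ let
$$\Om_t=\big\{r\omega\ :\ 0\le r<1+th(\omega)+t^2g(\omega)\big\}.$$
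There is a symmetric $N\times N$ matrix $M_h$, independent of $g$, with trace $\gamma_L\|h\|_S^2$ and equal to zero for $h=0$, such that
$$|\Om_t|=|B|+O(t^3),\qquad\la_{k_0+p}(\Om_t)\le b+\frac{\mu_p}{\beta}\,t^2+O(t^3)\quad(1\le p\le N).$$
Here $\mu_1\le\dots\le\mu_N$ are the eigenvalues of $M=M_h-\int_Sg\,Y\otimes Y$.
\end{lemm}

\begin{proof}
The first formula follows by expanding $|\Om_t|=\frac1d\int_S(1+th+t^2g)^d$. The function $hY$ has finitely many angular degrees, all larger than $\ell$. So there is a solution $v$ of $\Delta v+bv=0$ on $\R^d$, with the same degrees, such that $v=hY$ on $S$. Set $Z=U+tv$ and
$$z(\omega)=Z\big((1+th+t^2g)\omega\big).$$
By \eqref{fone}, in $C^1(S)$ we have
$$z=t^2e+O(t^3),\qquad e=\frac{d-1}2h^2Y+h\,\partial_rv-gY.$$
Let $R(r\omega)=\chi(r)z(\omega)$, where $\chi$ is smooth, vanishes near $0$ and equals $1$ for $r\ge1/2$. Then $u=Z-R\in H^1_0(\Om_t;\R^N)$ and $\|R\|_{C^1}=O(t^2)$. Since $Z$ solves the equation,
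\begin{equation}\label{quasi}
q(u_i,\xi)=-q_{\Om_t}(R_i,\xi)=O(t^2)\|\xi\|_{H^1}\qquad\text{for }\xi\in H^1_0(\Om_t).
\end{equation}
We take $\xi=u_j$ and integrate by parts. As $\partial_{\mathbf n}Z=-Y+O(t)$ on $\partial\Om_t$,
$$q(u_i,u_j)=-\int_{\partial\Om_t}R_i\,\partial_{\mathbf n}Z_j+O(t^4)=t^2\int_Se_iY_j+O(t^3).$$
This shows that $M=\int_Se\otimes Y$ is symmetric. It has the stated form, with
$$\operatorname{tr}M_h=\frac{d-1}2\|h\|_S^2+\int_Sv\cdot\partial_rv=\Big(\gamma_L-\frac{d-1}2\Big)\|h\|_S^2$$
by Lemma \ref{lmodes}, before the mean value of $g$ is taken into account. That mean value is fixed by $h$ and contributes $\frac{d-1}{2N}\|h\|_S^2\,\mathrm{Id}$ to $M$. We absorb this term in $M_h$, so that $\operatorname{tr}M_h=\gamma_L\|h\|_S^2$, and accordingly in the formula for $M$ the integral $\int_Sg\,Y\otimes Y$ is understood with $g$ replaced by its part of zero mean.

Since $\Om_t\supset(1-Ct)B$, on the span of the first $k_0$ eigenfunctions of $\Om_t$ we have $q(\xi)\le-c\|\xi\|^2$ and $\|\xi\|_{H^1}\le C\|\xi\|$. Take $\xi$ in this span and $\alpha$ in the span of the first $p$ eigenvectors of $M$, and set $\phi=\xi+\alpha\cdot u$. From \eqref{quasi} and $\|\alpha\cdot u\|^2=(\beta+O(t))|\alpha|^2$ we get, for a fixed $C_1$ and small $t$,
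$$q(\phi)-\Big(\frac{\mu_p}{\beta}t^2+C_1t^3\Big)\|\phi\|^2\le-\frac c2\|\xi\|^2+Ct^2\|\xi\||\alpha|+\Big(C-\frac{C_1\beta}2\Big)t^3|\alpha|^2,$$
with $C$ independent of $C_1$. If $C_1$ is large and $t$ is small, the right-hand side is negative unless $(\xi,\alpha)=0$. Hence the functions $\phi$ form a space of dimension $k_0+p$, and the min-max formula completes the proof.
\end{proof}

\begin{theo}\label{tnot}
Let $d\ge2$ and $k\notin\{1,d+1\}$. For small $t>0$ there are smooth domains $\Om_t\subset(1+Ct)B$ such that $|\Om_t\sd B|\to0$ as $t\to0$ and $F_k(\Om_t)<F_k(B)$.
\end{theo}

\begin{proof}
Write $\la_k(B)=j_{\nu+\ell,s}^2$. There are three cases.

Suppose that $\ell=1$ and $s=1$, so that $k_0=1$ and $2\le k\le d$. The map $g\mapsto\int_Sg\,\omega\otimes\omega$ sends $\HH_2$ onto the traceless symmetric matrices. We apply Lemma \ref{lpert} with $h=0$ and with $g\in\HH_2$ chosen so that $M=\operatorname{diag}(-1,\dots,-1,d-1)$. Then $\mu_{k-1}<0$, and $F_k(\Om_t)\le F_k(B)-ct^2$.

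Suppose that $\ell\in\{0,1\}$ and $s\ge2$, so that $k_0<k\le k_0+N$. By Lemma \ref{lsign} we can choose $L$ with $\gamma_L<0$, and then $h\in\HH_L\setminus\{0\}$. If $\ell=0$, we take $g$ constant. If $\ell=1$, we add to this constant the element of $\HH_2$ that cancels the traceless part of $M_h$. In both cases $M=N^{-1}\gamma_L\|h\|_S^2\,\mathrm{Id}$ is negative definite, and again $F_k(\Om_t)\le F_k(B)-ct^2$.

Suppose finally that $\ell\ge2$, and let $\Om_t=\{t<r<1\}$. Denote by $\la_{m,i}(t)$ the $i$-th eigenvalue of the radial problem of angular degree $m$ on $\Om_t$. Then $\la_{m,i}(t)\ge j_{\nu+m,i}^2$, and $\la_{m,i}(t)\to j_{\nu+m,i}^2$ as $t\to0$, because a point has zero capacity. Hence $\la_k(\Om_t)\le\la_{\ell,s}(t)$ for small $t$. The first $s$ radial eigenfunctions of degree $\ell$ of the ball are $O(r^\ell)$, with derivatives $O(r^{\ell-1})$. We multiply them by $\chi(r/t)$, where $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. This changes their mass and energy matrices by $O(t^{2\ell+d-2})$, and so
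\begin{equation}\label{hole}
\la_k(\Om_t)\le\la_k(B)+Ct^{2\ell+d-2}.
\end{equation}
Since $|\Om_t|=(1-t^d)|B|$ and $2\ell+d-2>d$, we get $F_k(\Om_t)<F_k(B)$ for small $t$.
\end{proof}

\begin{rema}\label{rsharp}
The exponent $2$ in \eqref{main} is optimal. Indeed, for $s=1$ and $h\in\HH_3\setminus\{0\}$, Lemma \ref{lpert} gives $F_k(\Om_t)-F_k(B)\le Ct^2$, while the $L^1$ distance of $\Om_t$ from every ball is at least $ct$.

The proof of \eqref{hole} also works for $\ell=1$. On the shell $\{t<r<1\}$ the deficit of $F_{d+1}$ is thus $O(t^d)$, whereas the deficit of $F_1$ has the order of the capacity of the hole, namely $t^{d-2}$ for $d\ge3$ and $|\log t|^{-1}$ for $d=2$. So no inequality of the form $F_{d+1}(\Om)-F_{d+1}(B)\ge c\,(F_1(\Om)-F_1(B))$ holds near the ball.
\end{rema}

\section{Local minimality for unions of balls}\label{sunion}

We recall that an eigenfunction $u$ of a domain, with eigenvalue $\la$ and $\|u\|=1$, satisfies
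\begin{equation}\label{sup}
\|u\|_{L^\infty}\le C_d\,\la^{d/4},
\end{equation}
see \cite[Example 2.1.8]{D89}. Together with the weighted term in \eqref{main}, this bound allows us to separate the components of a competitor.

\begin{theo}\label{tunion}
Let $\Theta=B_1\cup\dots\cup B_p$, where the $B_i$ are balls with pairwise disjoint closures. Then $\Theta$ is a local minimizer of $F_k$ if and only if there are $k_1,\dots,k_p\in\{1,d+1\}$ such that
$$k_1+\dots+k_p=k,\qquad\la_{k_1}(B_1)=\dots=\la_{k_p}(B_p).$$
\end{theo}

\begin{proof}
Let $b=\la_k(\Theta)$.

{\it Necessity.} Let $k_i$ be the number of eigenvalues of $B_i$ not exceeding $b$, so that $\sum_ik_i\ge k$. If $\Theta$ is a local minimizer, no $B_i$ can be replaced by arbitrarily close domains of smaller measure, disjoint from the other balls, in such a way that at least $k$ eigenvalues of the union remain less than or equal to $b$.

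Hence $b$ is an eigenvalue of every $B_i$, since otherwise we could shrink $B_i$. Thus $\la_{k_i}(B_i)=b$. Next, $k_i\in\{1,d+1\}$, since otherwise we could use the domains of Theorem \ref{tnot}, rescaled so that their $k_i$-th eigenvalue is $b$. Finally, if $\sum_ik_i>k$, one eigenvalue may be lost. We could then shrink $B_1$ if $k_1=1$, or use Theorem \ref{tnot} with the index $d$ if $k_1=d+1$. Therefore $\sum_ik_i=k$.

\smallskip
{\it Sufficiency.} The common value of the $\la_{k_i}(B_i)$ is $b$. Assume by contradiction that there are domains with $|\Om_n|=|\Theta|$, $|\Om_n\sd\Theta|\to0$ and $\la_k(\Om_n)<b$. Choose concentric balls $B_i\Subset B_i'\Subset B_i''$, with the $B_i''$ pairwise disjoint, and set
$$\Theta'=\bigcup_i\overline{B_i'},\qquad A_{n,i}=\Om_n\cap B_i'',\qquad m_n=|\Om_n\setminus\Theta'|,\qquad\Lambda_n=\la_k\Big(\bigcup_iA_{n,i}\Big).$$
Notice that $m_n\to0$. Fix smooth functions $\chi,\zeta$ with values in $[0,1]$ such that $\chi$ has compact support in $\bigcup_iB_i''$, $\zeta=0$ near $\Theta'$, and $\zeta=1$ wherever $\chi\ne1$.

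Let $u$ be one of the first $k$ normalized eigenfunctions of $\Om_n$. By the Faber--Krahn inequality on $\Om_n\setminus\Theta'$, the equation and \eqref{sup},
$$\int\zeta^2u^2\,dx\le Cm_n^{2/d}\int|\nabla(\zeta u)|^2\,dx\le Cm_n^{2/d}\int\big(b\zeta^2+|\nabla\zeta|^2\big)u^2\,dx\le Cm_n^{1+2/d}.$$
Consequently, for every $\xi$ with $\|\xi\|=1$ in the span of these eigenfunctions, we have $\|\chi\xi\|^2\ge1-Cm_n^{1+2/d}$ and
$$\int|\nabla(\chi\xi)|^2\,dx=-\int_{\Om_n}\chi^2\xi\,\Delta\xi\,dx+\int|\nabla\chi|^2\xi^2\,dx\le\la_k(\Om_n)+Cm_n^{1+2/d}.$$
The min-max formula gives
\begin{equation}\label{cut}
\Lambda_n\le\la_k(\Om_n)+Cm_n^{1+2/d}.
\end{equation}

Since $|A_{n,i}\sd B_i|\to0$ and $\la_{k_i+1}(B_i)>b$, Lemma \ref{lcomp} shows that $\la_{k_i+1}(A_{n,i})>\Lambda_n$ for large $n$. The disjoint sets $A_{n,i}$ have together at least $k=\sum_ik_i$ eigenvalues not exceeding $\Lambda_n$. Therefore $\la_{k_i}(A_{n,i})\le\Lambda_n$ for every $i$.

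We now apply Theorem \ref{tlocal} to a rescaled copy of $A_{n,i}$. The comparison balls converge to $B_i$, so the weight in \eqref{main} is bounded away from zero outside $B_i'$. We obtain
$$|A_{n,i}|\,\Lambda_n^{d/2}\ge b^{d/2}\big(|B_i|+c\,|A_{n,i}\setminus B_i'|\big).$$
Setting $m_n'=\sum_i|A_{n,i}\setminus B_i'|\le m_n$ and summing over $i$, we find
$$\big(|\Theta|-(m_n-m_n')\big)\Lambda_n^{d/2}\ge b^{d/2}\big(|\Theta|+c\,m_n'\big).$$
Hence $\Lambda_n\ge b+cm_n$. By \eqref{cut} this gives $\la_k(\Om_n)\ge b$ for large $n$, a contradiction.
\end{proof}

\begin{rema}
In the plane, two separated disks with radii in the ratio $j_{0,1}:j_{1,1}$ form a local minimizer of $F_4$; this is the conjectured optimal shape. On the other hand, three separated equal disks form a local minimizer of $F_3$ which is not a global one, because
$$3\pi j_{0,1}^2>\pi j_{1,1}^2=F_3(B).$$
The functional $F_3$ therefore has local minimizers at different levels, and the global conjectures of Section \ref{sintro} require an additional argument for sets far from the candidates.
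\end{rema}

\end{document}
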